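\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\MST}{MST}
\DeclareMathOperator{\MM}{MM}
\DeclareMathOperator{\HK}{HK}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The worst case for spanning trees and matchings]{On the honeycomb as the worst case\\ for minimum spanning trees and matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the worst-case constants of the Euclidean minimum spanning tree and minimum matching in the plane. Among all sets of $n$ points in the unit square, the longest minimum spanning tree has length $(4/3)^{1/4}\sqrt n+O(1)$, and the longest minimum matching has length $12^{-1/4}\sqrt n+O(1)$. The first formula also holds for the Held--Karp relaxation of the travelling salesman problem. In each case, almost all Voronoi cells of an extremal set are almost regular hexagons. The proofs combine Euler's formula with a sharp inequality for triangles. The same method shows that the squared edge lengths of a minimum spanning tree in the unit square add up to at most $3$, with equality only for the four corners.
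\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a convex body, and let $F(X)$ be the length of the shortest network of a prescribed kind on a finite set $X$. We look for the $n$ points of $\Omega$ which make this network as long as possible:
\begin{equation}\label{pb}
L_n(F,\Omega)=\sup\big\{F(X)\ :\ X\subset\Omega,\ \#X=n\big\}.
\end{equation}
The classical choices are the travelling salesman tour, the minimum spanning tree and the minimum matching. The natural candidate for $X$ is a piece of the triangular lattice, that is, the set of centres of a honeycomb. For tours and trees, its asymptotic optimality means that
\begin{equation}\label{law}
\lim_{n\to\infty}\frac{L_n(F,\Omega)}{\sqrt{n|\Omega|}}=\Big(\frac43\Big)^{1/4}=1.0745\ldots,
\end{equation}
and for matchings the constant is to be halved.

Problem \eqref{pb} goes back to Fejes T\'oth \cite{FT} and Few \cite{Few}. For the unit square the limits are known to exist \cite{SRP,SS,Yu}, but to our knowledge none of them has been determined. For matchings, Supowit, Reingold and Plaisted \cite{SRP} placed the limit between $0.537$ and $1/\sqrt2$. For tours, and hence for trees, Karloff \cite{Ka} obtained the upper bound $1.392$; see \cite{BCD} for a recent account. The bound $0.995$ of Chung and Graham \cite{CG} for Steiner trees does better for spanning trees, but even with the Steiner ratio $\sqrt3/2$ it gives only $1.149$. Snyder and Steele \cite{SnS} pointed out the problem of determining the structure of the extremal sets, and proved equidistribution results for them. For trees in the $\ell^1$ norm, whose balls tile the plane, the sharp constant is known \cite{Ra}.

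We prove \eqref{law} for spanning trees, and its analogue for matchings, with a bounded error term in $L_n$. We also prove that extremal sets are asymptotically hexagonal. For tours we obtain the same conclusions only for the Held--Karp relaxation; the problem for tours themselves is not solved here.

The method comes from the work of Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV} on optimal convex partitions, which in turn builds on Fejes T\'oth's. They compare each cell with a regular polygon, control the combinatorics by Euler's formula, and conclude by convexity. Here no partition is given, the points need not be separated, and $F$ is not a sum of local terms. We take the Delaunay triangles as cells, and we use Euler's formula twice: to count the cells, and to show that suitable sums of cell energies dominate $F$.

Some other ingredients have precedents. Sharp inequalities involving the area and the perimeter of the convex hull were proved for separated sets by Oler \cite{Ol} and, through triangulations, by Folkman and Graham \cite{FG}. The weights $x_e$ below are the normalized dihedral angles in Rivin's characterization of ideal polyhedra \cite{Ri}, and their cut inequalities are a form of his necessary conditions. Dillencourt and Smith \cite{DS} related these conditions to Hamiltonian cycles, toughness and matchings. Amb\"uhl \cite{Am} used Delaunay triangles to obtain the sharp bound on the squared edge lengths of a minimum spanning tree in a disc whose centre is one of the points.

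The results are stated in Section \ref{s:main} and proved in Sections \ref{s:finite}--\ref{s:square}. Two elementary computations are left to the Appendix.

\section{Main results}\label{s:main}

We use the following notation:
\begin{itemize}
\item $\Omega$ is a compact convex subset of $\R^2$ with nonempty interior;
\item $|\cdot|$ is the area of a region or the length of a segment;
\item $d_n=\big(2|\Omega|/(\sqrt3\,n)\big)^{1/2}$ is the spacing of the triangular lattice of density $n/|\Omega|$, so that $nd_n=(4/3)^{1/4}\sqrt{n|\Omega|}$;
\item given weights $z_e$ on the segments joining points of $X$, and $S\subset X$, we write $z(S)$ for the total weight of the segments with both ends in $S$, and $z(\partial S)$ for that of the segments with exactly one end in $S$.
\end{itemize}

\begin{definition}
Let $X\subset\R^2$ have $n$ points. For $q>0$, $\MST_q(X)$ is the minimum of $\sum_e|e|^q$ over the spanning trees of $X$, and $\MST=\MST_1$. We denote by $\MM(X)$ the least length of a matching of $X$ with $\lfloor n/2\rfloor$ edges. The Held--Karp bound \cite{HK} is
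\[
\HK(X)=\min\Big\{\sum_e z_e|e|\ :\ z\ge0,\ \ z(\partial\{p\})=2\ \ \forall p\in X,\ \ z(\partial S)\ge2\ \ \forall\,\emptyset\ne S\subsetneq X\Big\}.
\]
\end{definition}

\begin{theorem}\label{t:const}
For every $n\ge4$,
\begin{align*}
(n-1)d_n&\le L_n(\MST,\Omega)\le nd_n+\tfrac12\Per(\Omega),\\
\lfloor n/2\rfloor d_n&\le L_n(\MM,\Omega)\le \tfrac12nd_n+\tfrac12\Per(\Omega),\\
nd_n&\le L_n(\HK,\Omega)\le nd_n+\tfrac32\Per(\Omega).
\end{align*}
\end{theorem}

\begin{theorem}\label{t:cryst}
Let $F$ be one of $\MST$, $\MM$, $\HK$, and let $X_n\subset\Omega$ be sets of $n$ points such that $F(X_n)/L_n(F,\Omega)\to1$. Let $\varepsilon>0$. For all but $o(n)$ points $p\in X_n$, the Voronoi cell of $p$ is a hexagon within Hausdorff distance $\varepsilon d_n$ of a regular hexagon with centre $p$ and area $|\Omega|/n$.
\end{theorem}

For trees there are also inequalities which are attained by finite sets. We call $X$ a \emph{lattice patch} if it is the vertex set of a triangulation of its convex hull into equilateral triangles.

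\begin{theorem}\label{t:finite}
Let $X$ be a set of $n$ points, not all on a line, with convex hull $K$. Let $n_0$ of the points lie on $\partial K$, dividing it into segments of lengths $\ell_1,\dots,\ell_{n_0}$. Then
\begin{align}
\MST(X)&\le\Big(\frac{(2n-n_0-2)\,|K|}{\sqrt3}\Big)^{1/2}+\frac12\sum_i\ell_i,\label{lin}\\
\MST_2(X)&\le\frac2{\sqrt3}\,|K|+\frac12\sum_i\ell_i^2.\label{quad}
\end{align}
Both are equalities for every lattice patch.
\end{theorem}

We give two applications of \eqref{quad}.

\subsection{Power-weighted trees}
The worst-case growth of $\MST_q$ was studied in \cite{Yu}. It is unbounded precisely when $q<2$, and the triangular lattice is asymptotically extremal in this whole range.

\begin{corollary}\label{c:power}
For every $q\in(0,2)$,
\[
\lim_{n\to\infty}\frac{L_n(\MST_q,\Omega)}{n^{1-q/2}}=\Big(\frac{2|\Omega|}{\sqrt3}\Big)^{q/2}.
\]
\end{corollary}

\subsection{Squared lengths in the unit square}
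The problem of the largest value of $\MST_2$ on subsets of the unit square originates with Gilbert and Pollak \cite{GP}. The four corners give $3$. The best upper bound known to us is $3.411$, due to Aichholzer et al.\ \cite{Ai}. Inequality \eqref{quad} gives $2+2/\sqrt3<3.155$ at once, and a refinement of it closes the gap.

\begin{theorem}\label{t:square}
Every nonempty finite set $X\subset[0,1]^2$ satisfies $\MST_2(X)\le3$. Equality holds only if $X$ consists of the four corners.
\end{theorem}

\section{Proof of Theorem \ref{t:finite}}\label{s:finite}

Fix a Delaunay triangulation $\cD$ of $X$. This is a triangulation of $K$ with vertex set $X$ such that the open circumdisc of each triangle contains no point of $X$. We write $\theta_{T,e}$ for the angle of the triangle $T$ opposite to its edge $e$. If $T$ and $T'$ share $e$, then
\begin{equation}\label{del}
\theta_{T,e}+\theta_{T',e}\le\pi.
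\end{equation}
By Euler's formula, $\cD$ has $t=2n-n_0-2$ triangles.

For $p,p'\in X$, let $u(p,p')$ be the least $r$ such that $p$ and $p'$ are joined by a chain of points of $X$ with steps of length at most $r$. For an edge $e=pp'$ put $u_e=u(p,p')$, so that $u_e\le|e|$.

\begin{definition}
A subcomplex $\cC$ of $\cD$ is \emph{admissible} if it contains all the vertices, is connected, and has connected complement in $\R^2$. A side of an edge $e$ of $\cC$ is \emph{free} if no triangle of $\cC$ is attached to $e$ on that side. The number of free sides of $e$ is $m_e\in\{0,1,2\}$.
\end{definition}

We need two lemmas. The first bounds the tree by local quantities. The second has the role of the polygonal Faber--Krahn inequality in \cite{BFVV}.

\begin{lemma}\label{l:euler}
Let $g:(0,\pi)\to\R$ satisfy, whenever $\alpha,\beta,\gamma$ are the angles of a triangle,
\begin{itemize}
\item[(G1)] $g(\alpha)+g(\beta)+g(\gamma)\ge\frac12$;
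\item[(G2)] $g(\beta)+g(\gamma)\ge\frac{\alpha}{2\pi}$.
\end{itemize}
Let $\cC$ be admissible, and give its edges the weights
\[
w_e=\frac{m_e}2+\sum_{T\in\cC,\ T\supset e}g(\theta_{T,e}).
\]
\begin{itemize}
\item[(i)] For every partition of $X$ into $k$ classes, the edges of $\cC$ which join different classes have total weight at least $k-1$.
\item[(ii)] For every $q>0$, we have $\MST_q(X)\le\sum_{e\in\cC}w_eu_e^q$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:tri}
For every triangle $T$,
\[
W(T):=\sum_{e\subset\partial T}\Big(\frac12-\frac{\theta_{T,e}}\pi\Big)|e|\le\Big(\frac{|T|}{\sqrt3}\Big)^{1/2}.
\]
If the ratio of the two sides tends to $1$ along a sequence of triangles, then their angles tend to $\pi/3$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:euler}]
(i) Call an edge \emph{crossing} if it joins different classes. A triangle has $0$, $2$ or $3$ crossing edges. Let $t_j$ be the number of triangles of $\cC$ with $j$ crossing edges, $E$ the number of crossing edges of $\cC$, and $M$ the sum of $m_e$ over these edges. Counting sides of edges gives
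\[
2E=2t_2+3t_3+M.
\]
Let $\cL$ consist of the simplices of $\cC$ whose vertices lie in a single class. It has $k'\ge k$ connected components. Let $\nu$ be the number of bounded components of $\R^2\setminus\cL$. By Euler's formula, $\cL$ has Euler characteristic $k'-\nu$, while $\cC$ has Euler characteristic $1$. Hence $1=k'-\nu-E+t_2+t_3$, and
\begin{equation}\label{count}
k-1\le k'-1=\nu+\frac{t_3}2+\frac M2.
\end{equation}

If $T$ has exactly two crossing edges, let $\tau_T$ be the angle between them. By (G1) and (G2), the crossing edges have total weight at least
\[
\frac M2+\frac{t_3}2+\frac1{2\pi}\sum_T\tau_T.
\]
In view of \eqref{count}, it suffices to show that the triangles in each bounded component $U$ of $\R^2\setminus\cL$ contribute at least $2\pi$ to $\sum_T\tau_T$.

The complement of $\cC$ is connected and unbounded, so $U\subset\cC$. The edges of $\cL$ having $U$ on exactly one side form a graph with even degrees, which splits into edge-disjoint simple cycles. A generic ray from a point of $U$ crosses this graph an odd number of times. It therefore crosses one of the cycles, $\Gamma$, an odd number of times, and so $U$ lies inside $\Gamma$.

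Each edge $f$ of $\Gamma$ has on its inner side a triangle $T_f$ of $\cC$ whose interior lies in $U$. Since $T_f\notin\cL$ and $f\in\cL$, this triangle has exactly two crossing edges, and $\tau_{T_f}$ is its angle opposite to $f$. In particular, the triangles $T_f$ are distinct. The vertices of $\Gamma$ belong to one class, and the third vertex of any $T_f$ belongs to another. Fix one such third vertex $p$. It lies strictly inside $\Gamma$.

Orient $\Gamma$ counterclockwise. The signed angles subtended at $p$ by its edges add up to $2\pi$. If the angle subtended by $f$ is positive, then $p$ and $T_f$ lie on the same side of the line through $f$. As $p$ is not in the open circumdisc of $T_f$, this angle is at most $\tau_{T_f}$. Thus $\sum_f\tau_{T_f}\ge2\pi$.

(ii) For $r>0$, the relation $u(p,p')\le r$ divides $X$ into $k(r)$ classes. The tree produced by Kruskal's algorithm has exactly $k(r)-1$ edges longer than $r$. By (i),
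\[
k(r)-1\le\sum_{e\in\cC,\ u_e>r}w_e.
\]
Multiply by $qr^{q-1}$ and integrate over $r>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tri}]
We claim that there are $\lambda_i>0$ and $\varphi_i\in[0,\pi/2)$, $i=1,2,3$, such that
\begin{equation}\label{three}
\sum_i\varphi_i=\frac\pi2,\qquad \pi W(T)\le\sum_i\varphi_i\lambda_i,\qquad\sum_i\lambda_i^2\tan\varphi_i\le4|T|.
\end{equation}

\emph{Case 1: $T$ has no obtuse angle.} Let $\lambda_i$ be the side lengths and $\pi/2-\varphi_i$ the opposite angles. Then \eqref{three} holds with equalities, by Lemma \ref{l:cot}.

\emph{Case 2: $T=ABC$ is obtuse at $C$.} Let $a,b,c$ be the sides opposite to $A,B,C$, let $\alpha,\beta$ be the angles at $A,B$, and let $h$ be the height from $C$. With $\omega=\pi/2-\alpha-\beta>0$,
\[
\pi W(T)=\beta a+\alpha b+\omega(a+b-c)<\beta a+\alpha b+2h\omega.
\]
Take $A',B'$ on $AB$ with $\angle ACA'=\alpha$ and $\angle BCB'=\beta$. The isosceles triangles $ACA'$ and $BCB'$ have areas $\frac14b^2\tan\alpha$ and $\frac14a^2\tan\beta$. The remaining triangle $A'CB'$ has angles $2\alpha$, $2\omega$, $2\beta$. By Lemma \ref{l:cot}, its area is
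\[
\tfrac12h^2(\cot2\alpha+\cot2\beta)\ge h^2\tan\omega.
\]
So \eqref{three} holds with $(\varphi_i)=(\beta,\alpha,\omega)$ and $(\lambda_i)=(a,b,2h)$.

The function $\psi(\varphi)=\varphi^2\cot\varphi$, $\psi(0)=0$, is strictly concave by Lemma \ref{l:psi}. From \eqref{three} and the inequalities of Cauchy--Schwarz and Jensen,
\[
\pi W(T)\le\Big(4|T|\sum_i\psi(\varphi_i)\Big)^{1/2}\le\Big(12\,|T|\,\psi(\pi/6)\Big)^{1/2}=\pi\Big(\frac{|T|}{\sqrt3}\Big)^{1/2}.
\]
If equality is approached, strict concavity forces $\varphi_i\to\pi/6$. In Case 1 the angles then tend to $\pi/3$. In Case 2 they would tend to $\pi/6,\pi/6,2\pi/3$. This is excluded by continuity, since the inequality is strict for every obtuse triangle.
\end{proof}

\begin{proof}[Proof of \eqref{lin}]
Take $\cC=\cD$ and $g(\theta)=\frac12-\frac\theta\pi$. Then (G1) is an equality, and $g(\beta)+g(\gamma)=\alpha/\pi$ gives (G2). The weights are
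\begin{equation}\label{x}
x_e=1-\frac1\pi\sum_{T\supset e}\theta_{T,e},
\end{equation}
and they are nonnegative by \eqref{del}. By Lemma \ref{l:euler} (ii),
\begin{equation}\label{Lam}
\MST(X)\le\Lambda(X):=\sum_ex_e|e|=\sum_{T\in\cD}W(T)+\frac12\Per(K).
\end{equation}
Lemma \ref{l:tri} and the concavity of the square root give
\begin{equation}\label{Lam2}
\Lambda(X)\le\Big(\frac{t\,|K|}{\sqrt3}\Big)^{1/2}+\frac12\Per(K),
\end{equation}
which proves \eqref{lin}.
\end{proof}

\begin{proof}[Proof of \eqref{quad}]
Starting from $\cD$, repeat the following operation as long as possible. If an edge $e$ has a free side and belongs to a triangle $T$ with $\theta_{T,e}>\pi/2$, remove $e$ and $T$, keeping the other two edges of $T$. The complex stays admissible. The free side of $e$ is replaced by one free side of each of the other two edges. Since $T$ is obtuse, $\sum_em_e|e|^2$ decreases. The final complex $\cC$ therefore satisfies
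\begin{equation}\label{peel}
|\cC|\le|K|,\qquad\sum_{e\in\cC}m_e|e|^2\le\sum_i\ell_i^2.
\end{equation}

By Lemma \ref{l:cot}, the function $g(\theta)=\cot\theta/(2\sqrt3)$ satisfies (G1) and (G2). For each edge $e$ of $\cC$ we have $\sum_{T\in\cC,\,T\supset e}\cot\theta_{T,e}\ge0$. This follows from \eqref{del} if $m_e=0$, and from the stopping rule if $m_e=1$; if $m_e=2$ the sum is empty. In Lemma \ref{l:euler} (ii) we may thus replace $u_e$ by $|e|$ in the cotangent terms. The last identity of Lemma \ref{l:cot} then yields
\begin{equation}\label{refined}
\MST_2(X)\le\frac2{\sqrt3}|\cC|+\frac12\sum_{e\in\cC}m_eu_e^2.
\end{equation}
Together with \eqref{peel}, this proves \eqref{quad}.
\end{proof}

Finally, for a lattice patch of spacing $d$, the right sides of \eqref{lin} and \eqref{quad} are $(t+n_0)d^q/2=(n-1)d^q$, with $q=1$ and $q=2$ respectively. This is $\MST_q(X)$, and Theorem \ref{t:finite} is proved.

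\section{Proof of Theorems \ref{t:const} and \ref{t:cryst}}

The quantity $\Lambda$ of \eqref{Lam} controls the other two functionals as well. We use Edmonds' theorem \cite{Ed}: nonnegative edge weights $z$ on a finite graph are a convex combination of indicator vectors of matchings if and only if $z(\partial\{p\})\le1$ for every vertex $p$ and $z(S)\le(\#S-1)/2$ for every vertex set $S$ of odd cardinality.

\begin{lemma}\label{l:lp}
Let $X$ be a finite set, not contained in a line, and let $p_0\notin X$. Then
\[
\MM(X)\le\tfrac12\Lambda(X)+\tfrac12\diam X,\qquad
\HK(X\cup\{p_0\})\le\Lambda(X)+2\diam(X\cup\{p_0\}).
\]
\end{lemma}

\begin{proof}
Extend the weights \eqref{x} by zero to all pairs of points of $X$, and let $n=\#X$. In a triangle with vertex $p$, the angles opposite to the two edges at $p$ add up to $\pi$ minus the angle at $p$. Summing over these triangles, we get
\[
x(\partial\{p\})=2-\frac{\kappa_p}\pi,
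\]
where $\kappa_p\ge0$ is the exterior angle of $K$ at $p$, and $\kappa_p=0$ if $p$ is not a corner of $K$. Since $\sum_p\kappa_p=2\pi$, the total weight is $x(X)=n-1$. Apply Lemma \ref{l:euler} (i) to the partition made of a nonempty set $S$ and of $n-\#S$ singletons. It gives $x(X)-x(S)\ge n-\#S$, that is,
\begin{equation}\label{sub}
x(S)\le\#S-1.
\end{equation}

By Edmonds' theorem, $x/2$ is the expectation of a random matching. Its expected length is $\Lambda(X)/2$, and its expected number of edges is $(n-1)/2$. Complete it arbitrarily to a matching with $\lfloor n/2\rfloor$ edges. The expected number of added edges is at most $1/2$, which proves the first inequality.

Next, let $z=x$ on pairs of points of $X$, and $z_{p_0p}=\kappa_p/\pi$. Every point of $X\cup\{p_0\}$ has weighted degree $2$. For nonempty $S\subset X$, \eqref{sub} gives $z(\partial S)=2\#S-2x(S)\ge2$. Every cut of $X\cup\{p_0\}$ is of this form. So $z$ is feasible for $\HK$, and the second inequality follows.
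\end{proof}

\begin{proof}[Proof of Theorem \ref{t:const}]
\emph{Upper bounds.} The three functionals are continuous in the points, so we may assume that $X\subset\Omega$ is not contained in a line. By \eqref{Lam2}, any such set of at most $n$ points has $\Lambda\le nd_n+\frac12\Per(\Omega)$. Also $\diam\Omega\le\frac12\Per(\Omega)$. The bounds for $\MST$ and $\MM$ follow from \eqref{Lam} and Lemma \ref{l:lp}. For $\HK$, choose $p_0\in X$ such that $X\setminus\{p_0\}$ is not contained in a line, which is possible as $n\ge4$. Then apply Lemma \ref{l:lp} to $X\setminus\{p_0\}$.

\emph{Lower bounds.} A random translate of the triangular lattice of spacing $d_n$ has on average $n$ points in $\Omega$. Hence $\Omega$ contains $n$ points with mutual distances at least $d_n$. A spanning tree of these points has $n-1$ edges, the matchings under consideration have $\lfloor n/2\rfloor$ edges, and feasible weights for $\HK$ add up to $n$.
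\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cryst}]
For each $n$, rescale so that $d_n=1$. Then $|\Omega|=\sqrt3\,n/2$ and $\Per(\Omega)=O(\sqrt n)$. For large $n$ the set $X_n$ is not contained in a line, since otherwise $F(X_n)\le2\diam\Omega$. Put $Y_n=X_n$ if $F$ is $\MST$ or $\MM$. If $F=\HK$, put $Y_n=X_n\setminus\{p_0\}$ with $p_0$ as above. By Theorem \ref{t:const}, \eqref{Lam} and Lemma \ref{l:lp}, the Delaunay triangles of $Y_n$ satisfy
\[
\sum_TW(T)\ge n-o(n).
\]
Define
\[
\delta(T)=\frac14+\frac{|T|}{\sqrt3}-W(T)
=\bigg(\frac12-\Big(\frac{|T|}{\sqrt3}\Big)^{1/2}\bigg)^2+\bigg(\Big(\frac{|T|}{\sqrt3}\Big)^{1/2}-W(T)\bigg).
\]
By Lemma \ref{l:tri}, $\delta(T)\ge0$, and $\delta(T)\to0$ forces all side lengths of $T$ to tend to $1$. Let $n_0$ points of $Y_n$ lie on the boundary of its convex hull. There are at most $2n-n_0$ triangles, of total area at most $|\Omega|$, so
\[
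\frac{n_0}4+\sum_T\delta(T)\le n-\sum_TW(T)=o(n).
\]

Fix a small $\eta>0$. It follows that all but $o(n)$ points of $Y_n$ are interior vertices which belong only to triangles with side lengths in $[1-\eta,1+\eta]$. Such a point $p$ belongs to exactly six triangles. Their circumcentres are the vertices of the Voronoi cell of $p$. This cell is therefore within $O(\eta)$ of a regular hexagon with centre $p$ and area $\sqrt3/2$.

When $F=\HK$, reinserting $p_0$ changes one of these cells only if $|p-p_0|\le2$. By an area count, this happens for a bounded number of them.
\end{proof}

\section{Proof of Corollary \ref{c:power} and Theorem \ref{t:square}}\label{s:square}

\begin{proof}[Proof of Corollary \ref{c:power}]
The lattice sets used above give $L_n(\MST_q,\Omega)\ge(n-1)d_n^q$.

For the upper bound, fix $\varepsilon>0$ and a convex polygon $P$ with $\Omega$ in its interior and $|P|\le|\Omega|+\varepsilon$. Choose a set $Y\subset\partial P$ of $N$ points, including the corners, which divides $\partial P$ into segments with $\sum\ell_i^2\le2\varepsilon$. Let $X\subset\Omega$ have $n$ points. Kruskal's tree on $X\cup Y$ is optimal for every exponent. Its degrees are at most $6$, since adjacent edges form angles of at least $\pi/3$. After deleting $Y$, we can thus reconnect it with at most $6N$ new edges. By H\"older's inequality and \eqref{quad},
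\[
\MST_q(X)\le(n+N)^{1-q/2}\Big(\frac2{\sqrt3}(|\Omega|+\varepsilon)+\varepsilon\Big)^{q/2}+6N(\diam\Omega)^q.
\]
Let $n\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:square}]
If a convex polygon lies in an $a\times b$ rectangle, the horizontal projections of its boundary segments are at most $a$ and add up to at most $2a$. Their squares add up to at most $2a^2$, and similarly for the vertical projections. So \eqref{quad} gives, for every nonempty finite subset $Y$ of the rectangle,
\begin{equation}\label{rect}
\MST_2(Y)\le\frac2{\sqrt3}ab+a^2+b^2\le\Big(1+\frac1{\sqrt3}\Big)(a^2+b^2).
\end{equation}
This also holds for collinear $Y$, for which $\MST_2(Y)\le a^2+b^2$.

Let $X\subset[0,1]^2$ satisfy $\MST_2(X)\ge3$. We must show that $X$ is the set of corners. It is not contained in a line. Let $\cC$ be the complex constructed in the proof of \eqref{quad}. By \eqref{peel} and \eqref{refined} we have $3\le\frac2{\sqrt3}|\cC|+2$, whence
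\begin{equation}\label{area}
1-|K|\le1-|\cC|\le1-\frac{\sqrt3}2<0.134.
\end{equation}

\medskip
\emph{Step 1: following the removed triangles.} To each side $s$ which is free at some stage of the construction we attach a number $G(s)$. We write $|s|$ and $u_s$ for the quantities of the underlying edge. If $s$ is a free side of the final complex $\cC$, let $G(s)=u_s^2$. Otherwise a triangle $T$ was removed through $s$, and $s$ was replaced by free sides $s',s''$ with $|s'|\ge|s''|$. In that case let
\[
G(s)=G(s')+G(s'')-\frac4{\sqrt3}|T|.
\]
By induction $G(s)\le|s|^2$, and \eqref{refined} becomes
\begin{equation}\label{G}
2\MST_2(X)\le\frac4{\sqrt3}|K|+\sum_{s\subset\partial K}G(s).
\end{equation}
Let $\gamma$ be the obtuse angle of $T$. Then $2|T|=|s'||s''|\sin\gamma\ge|s''|^2\sin^2\gamma$. Projecting $s$ on the line of $s'$ gives $|s|\ge|s'|+|s''||\cos\gamma|$. Since $4/\sqrt3>2$, we obtain
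\begin{equation}\label{step}
G(s)\le G(s')+|s''|^2\cos^2\gamma\le G(s')+(|s|-|s'|)^2,\qquad\tfrac12|s|<|s'|<|s|.
\end{equation}

\medskip
\emph{Step 2: no point of $X$ has a coordinate in $[0.38,0.62]$.} Suppose otherwise. By the symmetries of the square, we may assume that $X$ contains a point $p\in[0.38,0.62]\times[0,0.5]$. Every point of the lower half of the square is within $(0.62^2+0.5^2)^{1/2}<0.8$ of $p$. Hence
\begin{equation}\label{half}
u(p',p'')\le0.8\qquad\text{for all }p',p''\in X\cap\big([0,1]\times[0,0.5]\big).
\end{equation}

Consider the boundary edges of $\cD$ whose outer normal has negative vertical component. Their horizontal projections add up to at most $1$. Let $s_0$ be one with the largest horizontal projection $\xi$, and let $\zeta$ be its vertical projection. Let $R$ be the sum of the squared horizontal projections of the others. Then $R\le(1-\xi)^2$ and $\xi^2+R\le\xi$.

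The squared horizontal projections of the remaining boundary edges add up to at most $1$. The squared vertical projections of all boundary edges add up to at most $2$. So \eqref{G} gives $6\le4/\sqrt3+3-\zeta^2+R+G(s_0)$, and
\begin{equation}\label{big}
G(s_0)-\zeta^2+R>0.69.
\end{equation}
As $G(s_0)\le\xi^2+\zeta^2$, we infer $\xi>0.69$ and $\xi^2+(1-\xi)^2>0.69$. Therefore $\xi>0.8$.

Let $H(s)$ be the largest ordinate of a point of $s$. The part of the square below $s_0$ lies outside $K$ and has area at least $\xi H(s_0)/2\ge0.4\,H(s_0)$. By \eqref{area}, $\zeta\le H(s_0)<0.335$. Thus $0.8<|s_0|<1.2$.

Set $s_{j+1}=s_j'$, and let $T_j$ be the triangle removed through $s_j$. Stop at the first index $J$ such that $|s_J|\le0.8$ or $s_J$ is a free side of $\cC$. By \eqref{step},
\[
G(s_0)\le G(s_J)+(|s_0|-|s_J|)^2.
\]
We claim that
\begin{equation}\label{claim}
G(s_0)\le0.64+(|s_0|-0.8)^2.
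\end{equation}

$\bullet$ \emph{Case 1: $|s_J|\le0.8$.} Then $J\ge1$, and $|s_J|>0.4$ by \eqref{step}. Since $|s_0|<1.2$, the function $\lambda^2+(|s_0|-\lambda)^2$ attains its maximum over $[0.4,0.8]$ at $\lambda=0.8$. As $G(s_J)\le|s_J|^2$, \eqref{claim} follows.

$\bullet$ \emph{Case 2: $|s_J|>0.8$.} Then $G(s_J)=u_{s_J}^2$. For $j<J$, let $h_j$ be the height of $T_j$ over $s_j$. Its foot lies on $s_j$, because the opposite angle is obtuse. So $H(s_{j+1})\le H(s_j)+h_j$, and also $|T_j|\ge0.4\,h_j$. The triangles $T_j$ and the region below $s_0$ have disjoint interiors, all outside $\cC$. Hence
\[
0.4\,H(s_J)\le1-|\cC|<0.134,
\]
and $s_J$ lies in the lower half of the square. By \eqref{half}, $G(s_J)\le0.64$, and \eqref{claim} follows again.

Finally, $(|s_0|-0.8)^2-\zeta^2=\xi^2-1.6\,|s_0|+0.64\le(\xi-0.8)^2$. Since $0.8<\xi\le1$, \eqref{claim} yields
\[
G(s_0)-\zeta^2+R\le0.64+(\xi-0.8)^2+(1-\xi)^2\le0.68,
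\]
contradicting \eqref{big}.

\medskip
\emph{Step 3: the four corner clusters.} By Step 2, $X$ splits into sets $X_1,\dots,X_4$ contained in the corner squares of side $0.38$. None is empty. Otherwise $K$ would miss the interior of a right triangle with legs $0.62$, whose area exceeds $0.19$, against \eqref{area}.

Let $a_i$ and $b_i$ be the largest horizontal and vertical distances of a point of $X_i$ from its corner. Put
\[
S=\sum_i(a_i+b_i),\qquad Q=\sum_i(a_i^2+b_i^2)\le0.38\,S.
\]
If the corners $i,j$ lie on the same horizontal side, join two points realizing $a_i$ and $a_j$. The squared length of this link is at most
\[
(1-a_i-a_j)^2+\max(b_i,b_j)^2\le1-2(a_i+a_j)+2(a_i^2+a_j^2)+b_i^2+b_j^2.
\]
Do the same along the vertical sides, exchanging the roles of $a$ and $b$. The squared lengths of the four links add up to at most $4-2S+3Q$. Discard the longest link, and add a minimum spanning tree of each $X_i$. This gives a spanning tree of $X$, so by \eqref{rect}
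\[
3\le\MST_2(X)\le\frac34(4-2S+3Q)+\Big(1+\frac1{\sqrt3}\Big)Q\le3-1.5\,S+3.83\,Q\le3-0.04\,S.
\]
Hence $S=0$. Thus $X$ is the set of the four corners, for which $\MST_2(X)=3$.
\end{proof}

\section{Appendix}

\begin{lemma}\label{l:cot}
Let $T$ be a triangle with angles $\alpha,\beta,\gamma$ and opposite sides $a,b,c$. Then
\[
\cot\beta+\cot\gamma\ge2\tan\frac\alpha2\ge\alpha,\qquad\cot\alpha+\cot\beta+\cot\gamma\ge\sqrt3,
\]
\[
a^2\cot\alpha+b^2\cot\beta+c^2\cot\gamma=4|T|.
\]
\end{lemma}

\begin{proof}
We have $\cot\beta+\cot\gamma=\sin\alpha/(\sin\beta\sin\gamma)$ and $2\sin\beta\sin\gamma\le1+\cos\alpha$, which gives the first assertion. With $\tau=\tan(\alpha/2)$, the second follows from
\[
\cot\alpha+2\tau=\frac{1+3\tau^2}{2\tau}\ge\sqrt3.
\]
For the third, use $a^2=2|T|(\cot\beta+\cot\gamma)$, its two analogues, and the identity $\cot\alpha\cot\beta+\cot\beta\cot\gamma+\cot\gamma\cot\alpha=1$.
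\end{proof}

\begin{lemma}\label{l:psi}
The function $\psi(\varphi)=\varphi^2\cot\varphi$, with $\psi(0)=0$, is strictly concave on $[0,\pi/2]$.
\end{lemma}

\begin{proof}
The partial fraction expansion of the cotangent gives, for $0\le\varphi<\pi$,
\[
\psi(\varphi)=\varphi-\sum_{k\ge1}\frac{2\varphi^3}{k^2\pi^2-\varphi^2}=\varphi-2\sum_{j\ge1}\Big(\sum_{k\ge1}\frac1{(k\pi)^{2j}}\Big)\varphi^{2j+1}.
\]
All the nonlinear terms have negative coefficients.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ai} O. Aichholzer et al., \emph{Sum of squared edges for MST of a point set in a unit square}, Japan Conference on Discrete and Computational Geometry and Graphs, 2013.

\bibitem{Am} C. Amb\"uhl, \emph{An optimal bound for the MST algorithm to compute energy efficient broadcast trees in wireless networks}, ICALP 2005, Lecture Notes in Comput. Sci. \textbf{3580}, 1139--1150.

\bibitem{BCD} J. Balogh, F. C. Clemen, and A. Dumitrescu, \emph{On a traveling salesman problem for points in the unit cube}, arXiv:2310.02839.

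\bibitem{BFVV} D. Bucur, I. Fragal\`a, B. Velichkov, and G. Verzini, \emph{On the honeycomb conjecture for a class of minimal convex partitions}, Trans. Amer. Math. Soc. \textbf{370} (2018), 7149--7179.

\bibitem{CG} F. R. K. Chung and R. L. Graham, \emph{On Steiner trees for bounded point sets}, Geom. Dedicata \textbf{11} (1981), 353--361.

\bibitem{DS} M. B. Dillencourt and W. D. Smith, \emph{Graph-theoretical conditions for inscribability and Delaunay realizability}, Discrete Math. \textbf{161} (1996), 63--77.

\bibitem{Ed} J. Edmonds, \emph{Maximum matching and a polyhedron with $0,1$-vertices}, J. Res. Nat. Bur. Standards \textbf{69B} (1965), 125--130.

\bibitem{FT} L. Fejes T\'oth, \emph{\"Uber einen geometrischen Satz}, Math. Z. \textbf{46} (1940), 83--85.

\bibitem{Few} L. Few, \emph{The shortest path and the shortest road through $n$ points}, Mathematika \textbf{2} (1955), 141--144.

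\bibitem{FG} J. H. Folkman and R. L. Graham, \emph{A packing inequality for compact convex subsets of the plane}, Canad. Math. Bull. \textbf{12} (1969), 745--752.

\bibitem{GP} E. N. Gilbert and H. O. Pollak, \emph{Steiner minimal trees}, SIAM J. Appl. Math. \textbf{16} (1968), 1--29.

\bibitem{HK} M. Held and R. M. Karp, \emph{The traveling-salesman problem and minimum spanning trees}, Oper. Res. \textbf{18} (1970), 1138--1162.

\bibitem{Ka} H. J. Karloff, \emph{How long can a Euclidean traveling salesman tour be?}, SIAM J. Discrete Math. \textbf{2} (1989), 91--99.

\bibitem{Ol} N. Oler, \emph{An inequality in the geometry of numbers}, Acta Math. \textbf{105} (1961), 19--48.

\bibitem{Ra} D. Rautenbach, \emph{Rectilinear spanning trees versus bounding boxes}, Electron. J. Combin. \textbf{11} (2004), N12.

\bibitem{Ri} I. Rivin, \emph{A characterization of ideal polyhedra in hyperbolic $3$-space}, Ann. of Math. (2) \textbf{143} (1996), 51--70.

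\bibitem{SnS} T. L. Snyder and J. M. Steele, \emph{Equidistribution in all dimensions of worst-case point sets for the traveling salesman problem}, SIAM J. Discrete Math. \textbf{8} (1995), 678--683.

\bibitem{SS} J. M. Steele and T. L. Snyder, \emph{Worst-case growth rates of some classical problems of combinatorial optimization}, SIAM J. Comput. \textbf{18} (1989), 278--287.

\bibitem{SRP} K. J. Supowit, E. M. Reingold, and D. A. Plaisted, \emph{The travelling salesman problem and minimum matching in the unit square}, SIAM J. Comput. \textbf{12} (1983), 144--156.

\bibitem{Yu} J. E. Yukich, \emph{Worst case asymptotics for some classical optimization problems}, Combinatorica \textbf{16} (1996), 575--586.

\end{thebibliography}
\end{document}
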